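\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\net}{net}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\rg}{rg}

\title{Size-Ramsey numbers of cubic graphs\\ below the universality barrier}
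\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The size-Ramsey number $\hat r_r(H)$ is the least number of edges in a graph all of whose $r$-edge-colourings contain a monochromatic copy of $H$. Dragani\'c and Petrova proved that $\hat r_2(H)\le n^{3/2+o(1)}$ for every $n$-vertex graph $H$ of maximum degree three. We prove that for every $r$ there is an $\eps>0$ such that $\hat r_r(H)=O(n^{4/3-\eps})$ for all such $H$. A graph containing all cubic graphs on $n$ vertices has $\Omega(n^{4/3})$ edges, so the host graph has to depend on $H$. We obtain it by planting the structure of $H$ in a random graph, in a way that no colouring can destroy.
\end{abstract}

\section{Introduction}

Ramsey's theorem guarantees that for every graph $H$ and every $r$ there is a \emph{host graph} all of whose $r$-edge-colourings contain a monochromatic copy of $H$. Erd\H os, Faudree, Rousseau and Schelp~\cite{EFRS} asked how few edges a host can have. This minimum is the \emph{size-Ramsey number} $\hat r_r(H)$. It is linear in the order of $H$ for paths~\cite{Beck}, bounded degree trees~\cite{FP}, cycles~\cite{HKL}, and graphs of bounded degree and treewidth~\cite{BKM,KLWY}.

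Bounded degree alone does not give a linear bound. R\"odl and Szemer\'edi~\cite{RS} found $n$-vertex graphs of maximum degree three with $\hat r_2(H)\ge n(\log n)^{c}$, and conjectured that $n^{1+c}$ can be reached. Tikhomirov~\cite{Tik} raised their bound to $n\exp(c\sqrt{\log n})$.

The first subquadratic upper bound for maximum degree $\Delta$ was $n^{2-1/\Delta+o(1)}$, due to Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS}. It was improved for $\Delta\ge4$ by Allen and B\"ottcher~\cite{AB}. For $\Delta=3$, Conlon, Nenadov and Truji\'c~\cite{CNT} obtained $O(n^{8/5})$, and Dragani\'c and Petrova~\cite{DP} obtained $n^{3/2+o(1)}$ for two colours. Very recently Campos, Dahia, Marciano and Mota~\cite{CDMM} used a container lemma of Campos and Cheng~\cite{CC} to improve the exponent for all $\Delta\geq 4$. For $\Delta=3$ their bound is $O(n^{3/2}\log^3n)$, for any number of colours.

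In all these results a single host serves for every $H$. Such a host contains all cubic graphs on $n$ vertices, and hence has $\Omega(n^{4/3})$ edges~\cite{ACK}. Dragani\'c and Petrova~\cite[Section~7]{DP} raised the possibility that $\hat r_2(H)=o(n^{4/3})$ nevertheless holds for all cubic $H$. We show that it does, with a polynomial saving and for any number of colours.

\begin{theorem}\label{thm:main}
For every $r\ge2$ there are $\eps,C>0$ such that every $n$-vertex graph $H$ of maximum degree at most three satisfies $\hat r_r(H)\le Cn^{4/3-\eps}$.
\end{theorem}

Thus forcing a monochromatic copy of any one cubic graph is polynomially cheaper than merely containing all of them. Our $\eps$ is very small, and we do not determine the correct exponent.

Several of our ingredients come from earlier work. Random cliques were used as a host in~\cite{DP}, and products of small sets underlie the universal graphs of Alon and Capalbo~\cite{AC}. Applying the lemma of~\cite{CC} to copies of a large graph, and then finding a copy which avoids the resulting cover, is the strategy of~\cite{CDMM}. Our dense embedding is a variant of dependent random choice for hypergraphs~\cite{CFS}. The main new ingredient is the planting of $H$ in the host.

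Section~\ref{sec:outline} sketches the argument and Section~\ref{sec:prelim} collects tools. We prepare the graph $H$ in Section~\ref{sec:dec}, build the host in Section~\ref{sec:host}, and complete the proof in Section~\ref{sec:proof}. Section~\ref{sec:concl} lists some open problems.

\section{Proof outline}\label{sec:outline}

In a random graph with $N^3$ vertices and degree $N$, a subgraph $J$ of a cubic graph $H$ has about $N^{3v(J)-2e(J)}$ copies. For $J=H$ the exponent is zero. To lower the degree to $N^{1-\eps}$, we need to add a positive multiple of $e(J)$ to this exponent.

We take the vertices from a product set, and allow only edges whose ends agree on certain sets of coordinates. Each edge then lies in a `line', one of about $N^{1+\delta}$ parallel ones, where $\delta>0$ is small. If every vertex lay in a few random lines, three given lines would share a vertex with probability about $N^{-3\delta}$. By putting a vertex into three prescribed lines on purpose, we gain a factor $N^{3\delta}$. To use this, we choose vertices of $H$, called \emph{pins}, and disjoint trees whose leaves are the neighbours of the pins. Each tree is embedded in a prescribed line. This costs a factor $N^{1+\delta}$ per tree, so trees with many leaves give a net gain. Where $H$ has many short cycles, we gain from the cycles instead.

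The colouring decides which of the planted vertices can be used, and it may make one part of $H$ usable only in red and another only in blue. We therefore let each incidence between a vertex and a line stand for a short walk, which alternates between steps in $H$ and jumps in an expander. A single incidence can then serve several parts of $H$. This yields a colour in which we gain everywhere outside a set $X$ of polynomially small density. The set $X$ is embedded with one coordinate held constant, which gives a smaller gain on $X$ too.

The walks cost more edges than the gain on $X$ can pay for. For this reason the host has several layers, which get sparser as their expanders get stronger. Ramsey's theorem gives two layers with the same colour. The edges at the pins are taken from the sparser one, and all other edges from the denser one. For the latter we use containers to pass to a dense colouring, and then embed with the local lemma.

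\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notation.} For a cubic graph $H$ and $Y\subseteq V(H)$, let $f(Y)=3|Y|-2e(Y)$ be the number of edges leaving $Y$. This function is submodular. We identify an edge set $J$ with the graph it spans. A \emph{half-edge} of $J$ is a pair $(v,e)$ with $v\in V(J)$ and $v\in e\in E(H)\setminus J$. There are $f(J):=3|V(J)|-2|J|$ of them. The \emph{pieces} of $J$ in a subgraph $K$ are the components of $(V(J)\cap V(K),J\cap E(K))$. The \emph{cycle rank} of a graph is the number of its edges outside a spanning forest.

We put $t=100$, and let $\delta>0$ be a sufficiently small absolute rational constant. The constants implied in $O(\delta)$ and $O(\delta^2)$ are absolute. The other constants are chosen in the order
\begin{equation}\label{eq:const}
r,\delta^{-1}\ll L\ll k^*\ll M'\ll R'\ll R\ll\theta^{-1}\ll\ell\ll\ell'\ll s\ll\rho\ll g,
\end{equation}
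where $x\ll y$ means that $y$ is large enough in terms of $x$ and everything before it. We also put
\[
M=L+10t^2,\qquad \xi=\frac{\delta^2}{2k^*},\qquad \kappa_j=g^{\,j-L-2},\qquad \eps_j=\frac{\kappa_j}{100}\qquad(j\in[L]).
\]
The letter $C$ denotes constants independent of $n$ and $H$.

\subsection{Probabilistic tools and containers}

We use the local lemma~\cite{AS} in the following form, which follows from the general one by taking $x_A=2^{d(A)}\PP(A)$.

\begin{lemma}\label{lem:LLL}
Consider finitely many events, where the event $A$ is determined by $d(A)$ members of a family of independent random seeds. Suppose that for every seed the sum of $2^{d(A)}\PP(A)$ over the events involving it is at most $1/2$. Then with positive probability no event occurs.
\end{lemma}

A family $\cG$ of non-empty sets \emph{covers} a hypergraph if every hyperedge contains a member of $\cG$.

\begin{theorem}[{Campos and Cheng~\cite[Theorem 1.1]{CC}}]\label{thm:cont}
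Let $\cH$ be a hypergraph on $V$ with edges of size at most $k$, and let $0<q<\zeta<1/2$. Every independent set $I$ has a \emph{fingerprint} of size at most $2^8q\zeta^{-1}|V|\log|V|\log k$, which is a subset of $I$ and determines a \emph{container} $V'\supseteq I$. Moreover, $\cH[V']$ has a cover $\cG$ with $\sum_{T\in\cG}q^{|T|}\le\zeta q|V'|$.
\end{theorem}

\begin{lemma}\label{lem:couple}
Suppose that any two sets of at least $m$ vertices of a graph are joined by an edge. Any two distributions on its vertices with atoms at most $\beta$ can be coupled so that the outcomes are adjacent with probability at least $1-\beta m$.
\end{lemma}
\begin{proof}
Take a measure of maximum mass on adjacent pairs whose marginals are dominated by the two distributions. No edge joins the two sets of unsaturated vertices, so one of them has fewer than $m$ elements. Couple the remaining mass arbitrarily.
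\end{proof}

\subsection{A Ramsey theorem for words}

The \emph{influence} of a coordinate on a set $D\subseteq\Omega^k$ is the probability that the other coordinates do not determine membership in $D$. We need Friedgut's junta theorem for finite product spaces.

\begin{theorem}[{\cite{Fri}, see \cite[Section 10.3]{OD}}]\label{thm:junta}
If all atoms of $\Omega$ have mass at least $\lambda$ and the influences on $D\subseteq\Omega^k$ sum to at most $I$, then $D$ differs in measure at most $\eta$ from a set determined by $O_{\lambda,I,\eta}(1)$ coordinates.
\end{theorem}

As in the work of Dinur and Safra~\cite{DS}, we combine it with Russo's formula.

\begin{lemma}\label{lem:words}
Let $r',m,d\in\mathbb N$ and $0<\alpha<p\le d/m<1$. Let $k$ be large and $z\le\alpha k$. Colour the words in $\{+,-,0\}^k$ having exactly $z$ zeros with $r'$ colours. Then there are maps $\iota\colon[k]\to\{0,\dots,m\}$ and $\epsilon\colon[k]\to\{+,-\}$, and words $w_{\tau,i}$ of one colour, indexed by $i\in[5]$ and by the $\tau\in\{+,-,*\}^m$ with exactly $d$ stars, such that, putting $\tau(0)=+$,
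\begin{enumerate}[label=(\alph*),nosep]
\item $w_{\tau,i}(l)=\epsilon(l)\tau(\iota(l))$ whenever $\tau(\iota(l))\ne*$;
\item if $i\ne i'$, then $w_{\tau,i}$ and $w_{\tau',i'}$ have at most $(p^2m/d+10^{-3})k$ common zeros.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_x$ be the product measure on $\{+,-,*\}^k$ in which a star has probability $x$ and the two signs are equally likely. Call a set \emph{decreasing} if it is closed under replacing stars by signs. Fix $\eta=3^{-m}/100$.

Suppose that $D$ is decreasing, $\alpha<x<x'\le p$ and $\mu_{x'}(D)\ge\eta$. We claim that boundedly many coordinates can be fixed to signs so that $\mu_x(D)\ge1-\eta$ afterwards. Indeed, $-\frac{d}{dy}\mu_y(D)$ is at least half the total influence, so the latter is at most $2/(x'-x)$ for some $y\in[x,x']$. Theorem~\ref{thm:junta} with error $\eta^2/4$ gives an assignment to boundedly many coordinates, conditioned on which $\mu_y(D)\ge1-\eta$. Replacing its stars by signs and lowering $y$ to $x$ can only increase this measure.

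Let $D_c$ be the decreasing set of those elements whose stars cannot be filled in to give a word of colour $c$. Fix $p=p_0>\dots>p_{r'}>\alpha$. Suppose that, after fixing some coordinates to signs, $\mu_{p_{c-1}}(D_1\cap\dots\cap D_{c-1})\ge1-\eta$. If $\mu_{p_{c-1}}(D_c)\ge2\eta$, the claim gives the same with $c$ in place of $c-1$. This cannot succeed $r'$ times, as an element with at least $z$ stars lies outside some $D_c$. So we reach a restriction and a colour $c$ with $\mu_p(D_c)<2\eta$.

On the fixed coordinates let $\iota=0$ and let $\epsilon$ be the fixed sign. Elsewhere choose $\iota\in[m]$ and $\epsilon$ uniformly at random. For each $(\tau,i)$ take the sequence $\epsilon(l)\tau(\iota(l))$, where $\pm*=*$. Independently keep each of its stars with probability $pm/d$, and otherwise replace it by a random sign. Each resulting sequence has law $\mu_p$ off the fixed coordinates, and two of them have a common star in a given place with probability at most $p^2m/d$. With positive probability all of them avoid $D_c$ and satisfy the bound in (b) for common stars. Fill in their stars.
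\end{proof}

\section{Graph decomposition}\label{sec:dec}

\subsection{Removing ladders}

A \emph{ladder} with $k$ rungs consists of disjoint paths $x_1\dots x_k$ and $y_1\dots y_k$ and the edges $x_iy_i$. A cubic graph is \emph{tame} if it contains neither $K_4$ nor a ladder with $12$ rungs. Our hosts will be partitioned into linearly ordered independent sets, called \emph{levels}. A subgraph is \emph{low} if it meets at most $t+1$ levels.

\begin{theorem}\label{thm:tame}
For every $r$ there is an $\eps>0$ such that every tame graph $H$ on at most $n$ vertices has a host $\Gamma$ with $O(n^{4/3-\eps})$ edges and the following property. In every $r$-colouring of $\Gamma$, some colour contains both a low copy of $H$ and $2n$ disjoint copies of $K_4$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:tame}]
Set the $K_4$ components of $H$ aside. While there is a ladder with $8$ rungs containing no merged vertex, merge $x_3$ with $y_4$ and $x_4$ with $y_5$. This keeps the maximum degree at most three, and each merged vertex stays adjacent to a vertex of degree two ($y_3$ or $x_5$). In the end there is no ladder with $12$ rungs, as its middle $8$ rungs could not contain a merged vertex. Make the graph cubic by attaching, through bridges, copies of $K_4$ with one edge subdivided. We get a tame graph $H^\circ$ on at most $16n$ vertices. The graph $H$ is contained in the disjoint union of $n$ copies of $K_4$ and the $2$-blow-up of $H^\circ$.

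Let $b$ be the $r$-colour Ramsey number of $K_{2t+2}$. Take the host $\Gamma$ for $H^\circ$ with $r^{b^2}$ colours, and blow up each vertex to an independent copy of $[b]$. An $r$-colouring of the blow-up gives each edge of $\Gamma$ a colour $[b]^2\to[r]$, where the first argument refers to the end in the lower level. Some such colour $c$ contains a low copy of $H^\circ$ and $n$ copies of $K_4$, all disjoint. Choose $2t+2$ indices on which $c(i,i')$ is constant for $i<i'$, and split them into consecutive pairs. In each of these copies, give the pairs to its levels in increasing order. This yields a monochromatic $H$.
\end{proof}

From now on $H$ is tame.

\subsection{Knots and rings}

\begin{lemma}\label{lem:knots}
There are disjoint vertex sets, called \emph{knots}, with the following properties. Each knot $K$ induces a connected graph of minimum degree at least two, with $f(K)\le4$ and $|K|\le10^5s$. Every triangle lies in a knot, and every $4$-cycle meets one. Every set $Y$ with $3\le|Y|\le s$ satisfies
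\[
\Phi(Y):=f(Y)+(1+\delta)\sum_{K:\,K\cap Y\neq\emptyset}\big(e(K\cap Y)-|K\cap Y|+1\big)\ge4+\delta .
\]
\end{lemma}
\begin{proof}
Call $Z$ \emph{critical} if $f(Z)\le4$, $3\le|Z|\le10^{4-f(Z)}s$, and every proper subset with at least three vertices has larger $f$. A critical set induces a connected graph of minimum degree at least two. Its cycle rank is $(|Z|-f(Z))/2+1$. As $H$ has no $K_4$, this is at least $\max(1,4-f(Z))$. The knots are the unions of the components of the intersection graph of the critical sets.

Build a knot from any one of its critical sets, at each step adding to the current union $U$ a critical set $Z\not\subseteq U$ which meets it. By the degree conditions, $U\cap Z$ contains an edge. If $|U\cap Z|\ge3$ or $f(Z)<4$, then $f(U\cap Z)>f(Z)$, so $f(U\cup Z)<f(U)$. Otherwise $f(U\cup Z)\le f(U)$. In that case each end of the edge $U\cap Z$ has one neighbour in $Z\setminus U$ and one outside $Z$. So $f(Z\setminus U)=4$, and by minimality $Z$ is a $4$-cycle. Hence there are at most four steps which decrease $f$, and each run of other steps grows at most two ladders. It follows that $f(K)\le f(Z)$ for every critical $Z\subseteq K$, and that $|K|\le6\cdot10^{4-f(K)}s$. Only the last assertion remains to be proved.

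For a knot $K$ meeting $Y$, let $H[K\cap Y]$ have $p$ components and cycle rank $c$, and send $b$ edges to $K\setminus Y$. Put $\Phi_K=b+(1+\delta)(c-p+1)$, so that $\Phi(Y)\ge\sum_K\Phi_K$. If $p=1$, then $\Phi_K\ge0$. If $p\ge2$, then each component contributes at least two to $b+c$, so $\Phi_K\ge3-\delta$. We are therefore done if two knots have $p\ge2$.

Suppose that no knot has $p\ge2$. We may assume $f(Y)\le4$. Then $Y$ contains a critical set $Z$ with $f(Z)\le f(Y)$, and $\Phi(Y)\ge f(Z)+(1+\delta)\max(1,4-f(Z))\ge4+\delta$.

Suppose that exactly one knot $K$ has $p\ge2$. Write $f(K\cap Y)=b+o$ and $f(Y)=b+h$. Every connected graph contributes at least three to the sum of $f$ and the cycle rank, so $\Phi_K+o\ge3p-(1+\delta)(p-1)\ge5-\delta$. As $\Phi(Y)\ge\Phi_K+h$, we may assume $h<o$. By submodularity, $f(K\cup Y)\le f(K)-(o-h)$. So $K\cup Y$ contains a critical set $Z$ with $f(Z)\le f(K)-(o-h)$; the size condition holds by our bound on $|K|$. Since $f(Z)<f(K)$, this set lies in another knot, and hence in $Y$. Its cycle rank is at least $o-h$, so $\Phi(Y)\ge\Phi_K+o$ again.
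\end{proof}

Next, repeatedly choose a shortest cycle at distance at least two from all cycles chosen before, as long as its length is at most $g$. Call the chosen cycles \emph{rings}. They are induced, and every cycle of length $l\le g$ is within distance one of a ring of length at most $l$. Rings may meet knots.

\subsection{Plantings}

A vertex $w$ of a tree is \emph{central} if, whichever edge is deleted, the side containing $w$ has at least two of the leaves.

\begin{defin}
A \emph{planting} consists of a set $P$ of \emph{pins} and of induced \emph{trees} in $H':=H-P$ such that:
\begin{enumerate}[label=(T\arabic*),nosep]
\item the neighbours of the pins, called \emph{terminals}, are exactly the leaves of the trees, and each is adjacent to one pin;
\item every tree has at least $3/\delta$ leaves, diameter at most $9\ell$, and distance more than $\rho$ from all rings;
\item distinct trees, and distinct terminals, are at distance at least $10$ in $H'$;
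\item every terminal is joined to a central vertex of some tree by a path in $H'$ of length at most $5\ell'$ which uses no tree edge.
\end{enumerate}
Let $U$ be the set of vertices at distance more than $\rho$ from all trees and rings. The \emph{leftover} of the planting is a fixed set $X\subseteq U$ maximising $|X|/\ell'-f(X)$.
\end{defin}

The empty planting is allowed. The next lemma enlarges a planting inside its leftover, even if an adversary forbids most of the connections between pins and trees.

\begin{lemma}\label{lem:plant}
Let $X\ne\emptyset$ be the leftover of a planting. There is a set $B$ of at least $|X|/\ell'$ ordered pairs $(h,v)$ of vertices at distance at most $5\ell$ with the following property. For every $B'\subseteq B$ with $|B'|\ge\theta|B|$, the planting can be enlarged by new trees and at least $|B|/\ell'$ new pins, adjacent only to new trees. The new pins have distinct labels $h$, the new trees have labels $v$, and $(h,v)\in B'$ whenever a pin labelled $h$ is adjacent to a tree labelled $v$.
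\end{lemma}
\begin{proof}
We have $f(X)\le|X|/\ell'$, and $H[X]$ has girth more than $g$. We work inside $X$, so nothing we do affects the old planting.

\emph{The set $B$.} Take a maximal set of \emph{centres} at pairwise distance more than $2\ell$ in $H[X]$, and assign each vertex to its nearest centre, breaking ties by a fixed order. This gives $m\ge2^{-2\ell-2}|X|$ connected \emph{cells}, each of radius at most $2\ell$ and containing the $\ell$-ball around its centre. For at least half of the centres $h$, the $10\ell$-ball in $H$ lies in $X$. By the girth condition, the cell of such an $h$ is adjacent to at least $2^\ell$ other cells. Fix $2^\ell$ of them, and the paths from $h$ to their centres through the two cells.

Independently make each cell a \emph{hub} with probability $p=2^{-30}/\ell$ and a \emph{target} with probability $p/\ell^2$, these options being exclusive. A fixed path from a hub to a target is \emph{clean} if no third hub or target comes within distance $20$ of it. Given the status of its two cells, this fails with probability at most $1/20$. By the Chernoff and Markov inequalities, a hub with fixed paths has at least $\ell$ clean paths with probability at least $1/2$. Keep only these hubs. By linearity of expectation, in some outcome their number $m'$ is at least $pm/8$ and there are at most $8m'/\ell^2$ targets. Let $B$ consist of the pairs of ends of $\ell$ clean paths from each hub.

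\emph{Pins and trees.} Given $B'$, at least $\theta m'/2$ hubs have three paths in $B'$. Choose three for each such hub. Their union has a unique vertex $x$ separating the three target centres from each other, and it lies in the hub. Make $x$ a pin, and call the paths from $x$ to the three centres its \emph{legs}. The tree of a target is the smallest subtree of the union of its legs which contains their terminals. It shrinks when pins are deleted. Cleanliness and girth give (T1), (T3) and the diameter bound. They also show that each terminal $y$ has a neighbour $y^+$ lying on no leg.

Remove all legs from $H[X]$. A remaining component with fewer than $\ell'$ vertices is a tree. A vertex of degree at most one in it cannot have two neighbours on legs: legs with a common hub or target would give a short cycle, and other legs are far apart. So the component has an edge leaving $X$. Split the other components into connected sets of sizes between $\ell'$ and $4\ell'$. Together with the small components, this gives at most $2|X|/\ell'$ \emph{zones}. A terminal $y$ belongs to the zone of $y^+$. Repeatedly delete all pins of a tree with fewer than $20\ell$ terminals, or of a zone with fewer than $2^{50\ell}$ terminals. By~\eqref{eq:const}, this deletes at most $\theta m'/8$ pins.

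\emph{Condition (T4).} From each zone which still has terminals choose one, so that the chosen terminals are at pairwise distance more than $40\ell$. This is an independent transversal in a graph of maximum degree at most $2^{40\ell+2}$, and it exists by the local lemma~\cite[Section 5.5]{AS}. From each chosen $y$, walk into its tree. At a branch vertex, stop if both branches ahead have at least two leaves. Otherwise delete the pin at the end of a branch with one leaf, and follow the other branch. The tree has diameter at most $8\ell+2$ and at least $20\ell$ leaves, so we stop at some vertex $w$. Delete the pin of $y$ as well.

No tree loses pins to two of these walks, so every tree keeps at least $11\ell\ge3/\delta$ leaves, and each $w$ is central in what remains of its tree. The path from $y$ to $w$ now has no tree edge. Every other terminal of the zone reaches $y$ through the zone, which gives (T4). At least $\theta m'/4\ge|B|/\ell'$ pins remain.
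\end{proof}

\subsection{The surplus of a subgraph}

Fix a planting, and let $J\subseteq E(H')$. A half-edge of $J$ is \emph{ordinary} if its edge lies in $H'$ and in no tree. Let $h(J)$ be the number of ordinary half-edges, $\cyc(J)$ the total cycle rank of the pieces of $J$ in knots, and $\rg(J)$ the number of rings contained in $J$. A piece of $J$ in a tree, with $b$ half-edges in that tree and $y$ terminals, has \emph{value} $b+\delta y-1-\delta$. Let $\tau(J)$ be the sum of these values. The \emph{surplus} of $J$ is
\[
S(J)=h(J)+(1+\delta)\cyc(J)+\xi\rg(J)+\tau(J).
\]
It is additive over components. Always $b+y\ge2$, and by (T2) the value of a piece is
\begin{equation}\label{eq:value}
\text{at least }b/3+\delta y\ \text{ if }b\ge2,\qquad \delta(y-1)\ \text{ if }b=1,\qquad\text{at least }\delta y/2\ \text{ if }b=0 .
\end{equation}

\begin{lemma}\label{lem:surplus}
Every planting, with leftover $X$, satisfies the following for all $J\subseteq E(H')$.
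\begin{enumerate}[label=(\alph*),nosep]
\item $f(J)+|V(J)\setminus X|\le g^{3/2}S(J)$.
\item If $S(J)\le100$ and $|J|\le2^{\sqrt g}$, then $|V(J)|\le s/3$.
\item The vertices within distance $2\rho/3$ of any one tree induce a forest and lie in no knot or ring.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $f(J)=h(J)+\sum(b+y)$, summed over the pieces in trees. By~\eqref{eq:value}, $b+y$ is at most $3/\delta$ times the value, unless $b=y=1$. In that case follow the path from (T4), starting at the terminal of the piece. We either meet an ordinary half-edge or reach a piece containing a central vertex, and such a piece does not have $b=y=1$. Hence $f(J)\le C_0S(J)$, where $C_0$ depends only on $\ell'$.

(a) Consider a vertex of $V(J)\setminus U$. If it is within distance $\rho$ of a tree, then it is within distance $2\rho$ of a pin, and so of a half-edge. Otherwise it is within distance $\rho$ of a ring, which is either contained in $J$ or within distance $\rho$ of a half-edge. So $|V(J)\setminus U|\le C_1g(f(J)+\rg(J))$, where $C_1$ depends only on $\rho$. For $Y=V(J)\cap U$, the choice of $X$ gives
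\[
|Y\setminus X|/\ell'\le f(X\cup Y)-f(X)\le f(Y)\le f(J)+3|V(J)\setminus U|,
\]
and (a) follows.

(b) Let $v=|V(J)|$. A graph with at most $v$ vertices and at least $5v/4$ edges has a cycle of length at most $l=O(\log v)$, see~\cite{AHL}, and here $l\le g$. At most $\rg(J)+4f(J)$ rings come within distance one of $V(J)$. Delete all vertices within distance one of such rings of length at most $l$. This destroys all cycles of length at most $l$ in $J$, so fewer than $5v/4$ of its $(3v-f(J))/2$ edges remain. Therefore $v=O((f(J)+\rg(J))\log v)$, which bounds $v$ in terms of $C_0$ and $\xi$.

(c) Every cycle of length at most $g$, and hence every knot, has a vertex at distance at least $\rho$ from all trees. Knots have at most $10^5s$ vertices, and the set in question has fewer than $g$.
\end{proof}

\section{The host graph}\label{sec:host}

\subsection{Points and words}

Let $\cK$ be a set of $k^*$ coordinates, split into a \emph{main group}, a \emph{ring group}, groups $1,\dots,L$, and one \emph{private} coordinate. From now on a \emph{word} is an element of $\{+,-,0\}^\cK$ which has $+$ in the private coordinate, a fraction $\alpha=(1+\delta)/(3-\delta^2)$ of zeros in the main group, and exactly one zero in each other group. Its set of zeros is its \emph{pattern}.

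We apply Lemma~\ref{lem:words} with $(m,d,p)=(11,4,0.335)$ in the main group, and with $(m,d,p)=(40,1,1/50)$ and $z=1$ in the other groups. A \emph{scheme} consists of $\iota$, $\epsilon$ and words $w_{\tau,i}$ satisfying (a) and (b), for each group. Its words are all the concatenations of these, with $+$ in the private coordinate. Choose the sizes of the groups to grow fast enough. Then we can apply the lemma from the largest group down, colouring a word of one group by the colouring which it induces on the smaller groups. Thus
\begin{equation}\label{eq:scheme}
\text{every colouring of the words with $(r+1)^{L^3}$ colours has a monochromatic scheme.}
\end{equation}
The \emph{special word} $w^*$ of a scheme is made of the words $w_{\tau,1}$ with $\tau=(+,\dots,+,*,\dots,*)$. Its pattern is denoted by $I^*$.

Give the coordinates \emph{weights} of total $3$. The main group has weight $3-\delta^2$, shared equally. Each coordinate of the ring group has weight $\xi$, each coordinate of group $j$ has weight $\kappa_j$, and the private coordinate has the rest. The zeros of a word in the main group have weight $1+\delta$. All patterns have the same weight
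\[
a\in[1+\delta,\,1+\delta+\delta^2].
\]
We may assume that $n$ is large. Choose $N$ with $n\le N^3/\log N=O(n)$ such that the powers of $N$ used as cardinalities below are integers. Let $|Z_k|=N^{\wt(k)}$. The elements of $\Pi=\prod_{k\in\cK}Z_k$ are called \emph{points}. We regard $V(H)$ as a subset of $\Pi$.

The next lemma decides which vertices of $H'$ will share which coordinates. Given $\pos\colon V(H')\to\mathbb Z^\cK$, a \emph{$k$-cluster} is a component of the spanning subgraph formed by the edges whose ends have the same $k$-th position.

\begin{lemma}\label{lem:layout}
Given a planting with leftover $X$, a scheme and $j\in[L]$, there are a proper colouring $\chi\colon V(H')\to[t]$, equal to $1$ exactly on the terminals, and a map $\pos\colon V(H')\to[-M,M]^\cK$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item for every edge $xx'$ with $\chi(x)<\chi(x')$, the vector $\sgn(\pos(x')-\pos(x))$ is a word of the scheme, and it is $w^*$ for tree edges;
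\item every cluster is a tree of the planting, a knot, a ring, a component of $H[X]$, or an induced star with at most three edges, none of them a tree edge;
\item each knot is a cluster for main coordinates of total weight $1+\delta$, each ring for one coordinate of the ring group, and the components of $H[X]$ for one common coordinate of group $j$, and all other clusters are trees or stars;
\item stars with at least two edges occur only in the main group and have their centre outside the knots, and any two edges lie in a common star for coordinates of total weight at most $0.95$;
\item a cluster has position $0$ if and only if it contains a terminal.
\end{enumerate}
\end{lemma}
\begin{proof}
In each group we specify disjoint induced subgraphs, called \emph{bundles}, and call the remaining edges \emph{single}. We then define heights $h_1,\dots,h_m\colon V(H')\to\{0,\dots,t\}$. An edge is \emph{flat} for $h_i$ if its ends have equal height. Each edge will be flat exactly $d$ times. The edges of bundles will be flat for the last $d$ heights, and along them the other heights will increase with $\chi$. Each component of the flat edges will be a bundle or an induced star of single edges. It will have height $0$ exactly if it contains a terminal.

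In the main group the bundles are the knots and the trees. Each of their vertices lies in at most one single edge. Take a minimal set $F$ of single edges which contains all those meeting a bundle and covers all vertices outside the bundles. Every edge of $F$ has an end of degree one in $F$, so $F$ is a star forest. Its stars are induced, since triangles lie in knots. Colour the components of $(V(H'),F)$ with $0,\dots,24$ so that components within distance two differ, using $0$ exactly for those containing a terminal. Let $h_1=\dots=h_4$ be this colouring. Put $\chi=4h_1+i$, where $i\in[4]$ numbers the vertices of each component, starting with the terminal if there is one. Vertices within distance two get different values of $\chi$.

The single edges outside $F$ form paths and cycles of length at least five. Label them by $\mathbb Z_7$ so that consecutive labels increase by $2$ or $3$. This is possible on a cycle of length $l\ge5$, because $[2l,3l]$ contains a multiple of $7$. The heights $h_5,\dots,h_{11}$ correspond to the seven arcs of four consecutive residues. For each arc, the flat edges are those in bundles and those with label in the arc. The latter form induced paths with at most two edges. Give the trees height $0$. Every other component has at most five outgoing edges, so these can be properly coloured with heights $1,\dots,6$.

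In the other groups the bundles are the trees, together with the rings in the ring group and the components of $H[X]$ in group $j$. No single edge has both ends in bundles. Colour the single edges with $[39]$ so that edges within distance two differ. For $i\le39$, obtain $h_i$ from $\chi-1$ as follows: on each edge of colour $i$, give an end outside the bundles the height of the other end. Obtain $h_{40}$ from $\chi-1$ by giving the trees height $0$ and the other bundles height $t$.

Properly colour the edges of $H'$ with $[5]$. In each group, give an edge the word $w_{\tau,i}$, where $\tau$ records how the heights change along it, with $*$ for flat. Here $i$ is the colour of the edge if it is single, and $i=1$ otherwise. Put $h_0=\chi-1$, and use it as the position in the private coordinate. For any other coordinate $k$, the position of $x$ is $5t\epsilon(k)h_{\iota(k)}(x)$ plus an offset of absolute value at most $2t$. This gives every non-flat edge the correct sign. On a flat bundle whose symbol is $\sigma\in\{1,-1,0\}$, use the offset $\sigma(\chi-1)$. On a flat star give the centre offset $0$, and give each leaf $x$ the offset $0$ or $\pm\chi(x)$ required by its symbol. If the star contains a terminal, subtract the offset of the terminal throughout. Properties (a)--(e) follow, where for (d) we use Lemma~\ref{lem:words}(b) and $3(0.335^2\cdot11/4+10^{-3})<0.95$.
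\end{proof}

\subsection{The layers}

For $i\in[L]$, fix a graph $\Lambda_i$ on $\Pi$ of maximum degree at most $N^{3\kappa_i}$ in which any two sets of $N^{3-2\kappa_i}$ vertices are joined by an edge. A random graph has these properties. Two points are \emph{$i$-close} if they are joined by a walk with at most $R$ steps in $\Lambda_i$ and at most $5\ell R$ steps in $H$. Each point is $i$-close to at most $\Delta_i:=N^{4R\kappa_i}$ points.

Level $i$ of the host is a copy of $\Pi\times[\Delta_i^2]$. For each point $\pi$, fix a list $\cL_i(\pi)$ of exactly $\Delta_i^3$ vertices of level $i$, containing all $(h,b)$ with $h$ being $i$-close to $\pi$. A \emph{node} of level $i$ is a pair $(\pi,u)$ with $u\in\cL_i(\pi)$. A \emph{selection} of level $i$ is an injection $\lambda_i$ with $\lambda_i(\pi)\in\cL_i(\pi)$ for all $\pi\in\Pi$.

For $3\le j\le L$, a \emph{$j$-clique} consists of a pattern $I$ and one node from each level below $j$, whose points all agree on $I$. \emph{Choose} each $j$-clique independently with probability $N^{1-\eps_j/2-(3-a)(j-2)}$. The \emph{layer} $G_j$ joins any two host vertices which appear in a common chosen $j$-clique. Our host is
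\[
\Gamma=G_3\cup\dots\cup G_L .
\]
Given selections $\lambda_1,\dots,\lambda_{j-1}$, a $j$-clique is \emph{selected} if its nodes have the form $(\pi,\lambda_i(\pi))$. We expect $\Theta(N^{4-\eps_j/2})$ selected $j$-cliques to be chosen.

Before fixing an outcome, we describe the sets which the chosen cliques must sample correctly. A \emph{$j$-pair} consists of a pattern $I$ and an edge between $(i,\pi)$ and $(i',\pi')$, where $i<i'<j$ and the points $\pi,\pi'$ agree on $I$. Given selections, it represents the pair of host vertices $\lambda_i(\pi)\lambda_{i'}(\pi')$. The set $V_j$ of $j$-pairs has size $\Theta(N^{6-a})$. Put
\[
q_j=N^{a-2-\eps_j}\qquad\text{and}\qquad D=N^{1-2\kappa_L}.
\]
A \emph{void} consists of a colour and the set of all $j$-pairs of a given pattern between $\{i\}\times A$ and $\{i'\}\times A'$, for some $A,A'\subseteq\Pi$. A \emph{$j$-record} consists of
\begin{itemize}[nosep]
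\item selections $\lambda_1,\dots,\lambda_{j-1}$, at most $LR$ voids, and a set $Z$ of host vertices;
\item for each of some colours $c$, a graph $E_c$ on the host vertices with at most $N^{4-\eps_j}$ edges, and a fingerprint for the hypergraph $\cH_c$ defined next.
\end{itemize}
The edges of $\cH_c$ are the sets of at most $e(H)$ many $j$-pairs which, together with $E_c$, contain a low copy of $H$. We apply Theorem~\ref{thm:cont} with $q=2q_j$ and $\zeta=1/\log N$, and fix a cover $\cG_c$ for each container. A $j$-pair $e$ is \emph{$c$-heavy} if $\sum_{e\in T\in\cG_c}q_j^{|T|-1}\ge1$. Since $|T|\le2^{|T|}$, only $O(|V_j|/\log N)$ pairs are heavy.

The colour $c$ is \emph{available} at a $j$-pair if the pair lies in the container for $c$, is not $c$-heavy, and lies in no void of colour $c$. The \emph{dense colouring} of the record gives each $j$-pair its least available colour, or the colour $0$ if there is none. A selected $j$-clique is \emph{fine} if any $r_4$ of its nodes span a pair of non-zero dense colour, where $r_4$ is the $r$-colour Ramsey number of $K_4$.

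\begin{lemma}\label{lem:host}
The cliques can be chosen so that the following hold.
\begin{enumerate}[label=(G\arabic*),nosep]
\item $e(G_j)\le N^{4-\eps_j/4}$ for all $j$.
\item For every $j$-record, each of the following properties holds for the same proportion, up to $o(1)$, of the selected $j$-cliques and of the chosen selected $j$-cliques: being fine, containing a heavy pair, meeting $Z$. There are $\Theta(N^{4-\eps_j/2})$ chosen selected $j$-cliques.
\item Fix a node, a pattern $I$, a set $A\subseteq\cK\setminus I$ and values on $A$. At most $N^{(1-\wt(A))_+}\log^2N$ chosen cliques of pattern $I$ contain this node and another node with these values.
\end{enumerate}
\end{lemma}
\begin{proof}
As $\prod_{i<j}\Delta_i^3\le N^{\eps_j/5}$, the expectations in (G1) and (G3) are $o(N^{4-\eps_j/4})$ and $o(N^{1-\wt(A)})$. There are at most $\exp(N^{4-\eps_j}\log^5N)$ many $j$-records. For each of them, an error of $1/\log N$ in (G2) has probability at most $\exp(-N^{4-\eps_j/2}/\log^3N)$. All three statements follow from Chernoff's inequality and a union bound.
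\end{proof}

Fix such a $\Gamma$. It has $O(N^{4-\eps_1})=O(n^{4/3-\eps_1/4})$ edges. Fix an $r$-colouring of $\Gamma$, and call a colour \emph{rich} if it contains $2n$ disjoint copies of $K_4$. To prove Theorem~\ref{thm:tame}, we assume from now on that
\begin{equation}\label{eq:assume}
\text{no rich colour contains a low copy of }H,
\end{equation}
and derive a contradiction. A void of colour $c$ is \emph{sparse} if at most $DN^3$ of its pairs lie in a chosen clique of the same pattern and represent an edge of colour $c$.

\begin{lemma}\label{lem:record}
Any selections $\lambda_1,\dots,\lambda_{j-1}$ and at most $LR$ sparse voids extend to a $j$-record in which all but an $o(1)$ proportion of the selected $j$-cliques are fine, and each $E_c$ consists of the edges of colour $c$ in $G_{j+1}\cup\dots\cup G_L$.
\end{lemma}
\begin{proof}
Use the rich colours. By (G1), the graphs $E_c$ are small enough. By~\eqref{eq:assume}, the $j$-pairs representing edges of colour $c$ form an independent set of $\cH_c$, and we take its fingerprint. Let $Z$ be a set of at most $8rn=o(N^3)$ vertices meeting every monochromatic $K_4$ whose colour is not rich.

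If a chosen selected clique is not fine, then it contains a monochromatic $K_4$ whose colour is unavailable at its pairs. So the clique meets $Z$, or contains a heavy pair, or contains a pair which lies in a void of its own colour. The first two cases make up an $o(1)$ proportion by (G2). By (G3) with $A=\cK\setminus I$, the third applies to $O(DN^3\log^2N)=o(N^{4-\eps_j/2})$ cliques. Now use (G2) once more.
\end{proof}

\subsection{Cores}

Fix a $j$-record as in Lemma~\ref{lem:record}. A \emph{frame} consists of a scheme, a colour $c\neq0$ and levels $i_1<\dots<i_t<j$. A \emph{box} $\omega$ assigns a value $\omega_k(p)\in Z_k$ to every coordinate $k$ and position $p\in[-M,M]$. It thus assigns a point $\omega(\mathbf p)$ to every $\mathbf p\in[-M,M]^\cK$. Its \emph{centre} is $\omega(\mathbf 0)$, and its \emph{anchor} consists of the values at non-zero positions. The box is \emph{valid} for the frame if the following \emph{conditions} hold: whenever $\sgn(\mathbf p'-\mathbf p)$ is a word of the scheme and $u<u'$, the $j$-pair with the pattern of this word between $(i_u,\omega(\mathbf p))$ and $(i_{u'},\omega(\mathbf p'))$ has dense colour $c$.

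We want boxes whose values can be resampled. Let $g'=g^2$ and $1=\eta_0\gg\eta_1\gg\dots\gg\eta_{g'}=:\eta$, where $\eta_1$ is small in terms of $g$. An \emph{instance} consists of an entry $(k,p)$, a \emph{round} $l\in[g']$, and at most $g'$ conditions. In these conditions, some occurrences of entries other than $(k,p)$ are replaced by unknowns, of which there are at most $g'$ in all. Given $\omega$ and values of the unknowns, let $A\subseteq Z_k$ be the set of values which satisfy all these conditions when put in place of $\omega_k(p)$. Let $\beta(\omega)$ be the probability, for uniformly random unknowns, that $\omega_k(p)\in A$ and $|A|<\eta_l|Z_k|$. A valid box is \emph{good} if $\beta(\omega)\le\sqrt{\eta_l}$ for every instance.

A \emph{core} $Q$ is a frame together with the anchor of a good box. Let $W(Q)\neq\emptyset$ be the set of centres which complete this anchor to a good box.

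\begin{lemma}\label{lem:cores}
There is a family of at most $R$ cores such that, for each frame, a uniformly random box has probability at most $2/R'$ of being valid while its centre lies in $W(Q)$ for no core $Q$ of the family with this frame.
\end{lemma}
\begin{proof}
The set $A$ does not depend on $\omega_k(p)$, so $\mathbb E\beta\le\eta_l$. The number of instances is bounded in terms of $g$. By Markov's inequality, a random box is valid but not good with probability at most $1/R'$. For each frame sample $R'$ random anchors, and keep those which give cores. Let $d(\pi)$ be the probability that a random anchor forms a good box with centre $\pi$. A random box is good with an uncovered centre with expected probability $\mathbb E_\pi\, d(\pi)(1-d(\pi))^{R'}\le1/R'$. The number of frames is at most $R/R'$.
\end{proof}

It is essential that $R$ does not depend on $\theta$, $g$ or $\eta$.

\section{The proof}\label{sec:proof}

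\subsection{Embedding with the help of a core}

Let $Q$ be a core for a $j$-record from Lemma~\ref{lem:record}, with colour $c$ and levels $i_1<\dots<i_t$. A \emph{pinning} for $Q$ consists of a planting, distinct vertices $u_x$ of level $j$ for its pins $x\in P$, and sets $N_y\subseteq W(Q)$ of size $D$ for its terminals $y$, such that:
\begin{enumerate}[label=(P\arabic*),nosep]
\item if $y$ is adjacent to the pin $x$, then $u_x\lambda_{i_1}(\pi)\in E_c$ for all $\pi\in N_y$;
\item for each tree, all points in the sets $N_y$ of its terminals agree on $I^*$;
\item for $A\subseteq\cK\setminus I^*$, at most $N^{(1-\wt(A))_+}\log^2N$ points of $N_y$ have given values on $A$;
\item every point lies in at most $D|P|\sqrt{\log N}/N^3$ of the sets $N_y$.
\end{enumerate}

\begin{prop}\label{prop:embed}
The leftover $X$ of every pinning has more than $N^{3-\kappa_j}/\log N$ vertices.
\end{prop}
\begin{proof}
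Suppose not. We shall find an edge of $\cH_c$ which lies in the container and contains no member of $\cG_c$, a contradiction. Write $q=q_j$ and $\eps=\eps_j$, and take $\chi$ and $\pos$ from Lemma~\ref{lem:layout}.

A \emph{variable} is a coordinate $k$ together with a $k$-cluster. It has weight $\wt(k)$ and takes values in $Z_k$. Values for all variables give a point $\phi(x)$ for each $x\in V(H')$. Placing $x$ at $(i_{\chi(x)},\phi(x))$ and using the patterns from Lemma~\ref{lem:layout}(a), they also give a $j$-pair $\phi(e)$ for each edge $e$. There are three kinds of variables.
\begin{itemize}[nosep]
\item The trees and the components of $H[X]$ in Lemma~\ref{lem:layout}(a,c) are \emph{fixed}. A tree takes the values given by (P2). A component of $H[X]$ takes the value of the anchor at its position.
\item Any other variable of position $0$ contains a unique terminal $y$, and \emph{belongs} to $y$. Its value is read off a uniformly random point $\phi(y)\in N_y$.
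\item The remaining variables are \emph{free}.
\end{itemize}
Let $\PP_0$ be the distribution in which the free variables are uniform and all choices are independent.

\medskip\noindent\emph{Step 1: counting images.} For $J\subseteq E(H')$, let $A_y(J)$ be the set of coordinates of the variables which belong to $y$ and meet $V(J)$. Put
\[
E(J)=\sum_{v\text{ free, meeting }V(J)}\wt(v)+\sum_y\min\big(1,\wt(A_y(J))\big)-(2-a)|J| .
\]

\begin{claim}\label{cl:E}
\begin{enumerate}[label=(\alph*),nosep]
\item Any given image of $V(J)$ has $\PP_0$-probability at most $q^{|J|}N^{-E(J)+\eps|J|+\delta^2S(J)}$.
\item $E(J)\ge S(J)/4+30\eps|J|$.
\item If $K$ is connected and vertex-disjoint from $J$, then $E(J\cup K)-E(J)\ge-O(\delta)S(K)$.
\end{enumerate}
\end{claim}
\begin{proof}
If $y\notin V(J)$ and $A_y(J)\ne\emptyset$, then the variables concerned all contain the non-tree edge of $H'$ at $y$. So $\wt(A_y(J))\le a$, and $J$ has an ordinary half-edge within distance two of $y$. In particular, at most $f(J)$ terminals have $A_y(J)\ne\emptyset$. By (P3), each contributes a factor of at most $N^{-\min(1,\wt(A_y(J)))+3\kappa_L}$. As $\kappa_L=g^{-2}$, part (a) follows from Lemma~\ref{lem:surplus}(a).

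For a variable $v$ meeting $V(J)$, let $\nu(v)$ be the total cycle rank of the pieces of $J$ in $v$, minus the number of pieces, plus one. Each vertex lies in variables of total weight $3$, and each edge in variables of total weight $a$. Hence, summing over the variables which meet $V(J)$,
\begin{equation}\label{eq:E}
E(J)=f(J)+\sum_v\wt(v)\nu(v)-\sum_{v\text{ fixed}}\wt(v)-\sum_y\big(\wt(A_y(J))-1\big)_+ .
\end{equation}
A terminal in $V(J)$ contributes $2-a$ to the last sum, and the other terminals contribute $O(\delta)h(J)$ in total. A piece in a tree, with its $b$ half-edges and $y$ terminals, contributes $b+(a-1)y-a$ to~\eqref{eq:E}. By~\eqref{eq:value}, this is $1+O(\delta)$ times its value. If $J$ has $v_X$ vertices and $e_X$ edges in $X$, the fixed variables in $X$ contribute $\kappa_j(e_X-v_X)$. By Lemma~\ref{lem:surplus}(a), this is at least $\kappa_j|J|/3-\delta^2S(J)$. Altogether,
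\begin{equation}\label{eq:loss}
E(J)\ge(1-O(\delta))S(J)+\frac{\kappa_j|J|}3-\sum_{v\text{ not fixed}}\wt(v)\,(\#\{\text{pieces in }v\}-1).
\end{equation}
In a star or a ring, the number of pieces minus one is at most $2/3$ of the number of half-edges inside it. In a knot the same holds once the cycle rank is added to the number of half-edges. All these half-edges are ordinary. So the last sum is at most $\frac23a(h(J)+\cyc(J))\le0.7S(J)$, which gives (b).

The increment in (c) satisfies~\eqref{eq:loss} for $K$, except that a non-fixed variable meeting both $J$ and $K$ is charged for all pieces of $K$ in it. Every charged piece has a half-edge inside its variable. The total charge is therefore at most $ah(K)\le aS(K)$, which gives (c).
\end{proof}

\noindent\emph{Step 2: blocks.} Two edges are \emph{linked} if they meet a common free variable, or meet variables belonging to the same terminal. Adjacent edges are linked, and each edge is linked to at most $C$ others. A \emph{block} is an edge set which is connected under this relation. Every $J$ splits into maximal blocks, and their images are independent under $\PP_0$.

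For connected $K$, put $\rt(K)=2$ if $K$ contains a terminal, otherwise $\rt(K)=3$ if it contains a tree vertex, and otherwise $\rt(K)=4$. Choose as its \emph{root} a terminal, a tree vertex or any vertex, respectively. We have:
\begin{equation}\label{eq:root}
\begin{minipage}{0.85\textwidth}
an edge at the root has at most $N^{\rt(K)}/q$ possible images, and any point is a possible image of at most $N^{\rt(K)-1}$ roots of the same kind.
\end{minipage}
\end{equation}
Indeed, $N^{3-a}$ points agree with a given one on a given pattern. By (P4), a point lies in at most $D$ sets $N_y$, and at most $N^{3-a}$ terminals have given values on $I^*$.

Let $B$ be a block with components $K_1,K_2,\dots$, in any order, and put $\sigma_i=E(K_1\cup\dots\cup K_i)-E(K_1\cup\dots\cup K_{i-1})$. Put $c_i=\min(3,(\sigma_i-0.9)_+)$ if $|K_i|\le3/\eps$, and $c_i=3$ otherwise. In Step 4, $N^{c_i}$ will be the price of locating $K_i$ inside a given member of the cover. Let
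\[
\net(B)=E(B)-\eps|B|-\delta^2S(B)-\rt(K_1)-\sum_{i\ge2}c_i .
\]

\begin{claim}\label{cl:net}
If $|B|\ge2$, then $\net(B)\ge\eps|B|$. If $|B|=1$, then $\net(B)\ge\eps-0.05$.
\end{claim}
\begin{proof}
We have $c_i\le0.8(\sigma_i)_++\eps|K_i|$, and $\sum_i(\sigma_i)_+\le E(B)+O(\delta)S(B)$ by Claim~\ref{cl:E}(c). By Claim~\ref{cl:E}(b),
\[
\net(B)\ge(0.05-O(\delta))S(B)+4\eps|B|-4 .
\]
So we may assume that $S(B)\le100$ and $|B|\le3/\eps$. Lemma~\ref{lem:surplus}(b) then gives $|V(B)|\le s/3$, and in particular $\kappa_j|V(B)|\le\delta^2$. We show two things:
\begin{enumerate}[label=(\roman*),nosep]
\item every component satisfies $E(K_i)\ge\rt(K_i)-O(\delta)$;
\item if $|B|\ge2$ and $\sigma_i<1/2$ for all $i\ge2$, then $E(B)\ge\rt(K_1)+\delta/2$.
\end{enumerate}
These suffice. If some $\sigma_i\ge1/2$ with $i\ge2$, then $\net(B)\ge1/2-O(\delta)$ by (i) and Claim~\ref{cl:E}(c). Otherwise all $c_i$ with $i\geq2$ vanish.

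Suppose first that $B$ comes within distance $\rho/2$ of a tree. Then $B$ and its variables, other than those given by $X$, lie in the forest from Lemma~\ref{lem:surplus}(c). Let a component $K$ have $v$ vertices and $y$ terminals, and meet $m$ trees. By~\eqref{eq:E},
\[
E(K)\ge v+2-(2-a)y-am-O(\delta).
\]
If $y,m\le1$, this is $\rt(K)+v-2-O(\delta)$. Otherwise (T3) gives $v\ge5\max(y,m)$, so $E(K)\ge7$. This proves (i), and it proves (ii) for connected $B$. If $B$ is disconnected, then every non-fixed variable meeting both $K_1$ and $K_2$ contains the unique path between them. These variables have total weight at most $a$, so $\sigma_2\ge E(K_2)-a-O(\delta)\ge1/2$, and (ii) holds vacuously.

Now suppose that $B$ is further than $\rho/2$ from all trees, so that $\rt=4$ for every component. A single edge has $E\ge4-\delta^2$. Let $J\subseteq B$ have at least two edges. Up to an error of $O(\delta^2)$, the right side of~\eqref{eq:E} is at least $f(J)+\sum\wt(v)\nu(v)$, with the sum over the main group only. Adding an edge with both ends in $V(J)$ changes this expression by $-2+1+\delta<0$, so we may evaluate it on $H[V(J)]$. A star then has $\nu<0$ only if its centre lies outside $V(J)$ and has two or three neighbours in $V(J)$. By Lemma~\ref{lem:layout}(d), such a centre costs at most $0.95$ or $2.85$, respectively. Adding it to $V(J)$ lowers $f$ by at least $1$ or $3$, respectively. Let $Y$ consist of $V(J)$ and all these centres, so that $3\le|Y|\le s$. Then $E(J)\ge\Phi(Y)-O(\delta^2)\ge4+\delta/2$ by Lemma~\ref{lem:knots}. This proves (i) and (ii).
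\end{proof}

Let $T$ be a set of $j$-pairs forming a connected graph. To specify a connected $K$ and an isomorphism from $K$ to $T$, choose the image of the root and then the root, after which there are $C^{|T|}$ choices. So~\eqref{eq:root} and the two claims give
\begin{equation}\label{eq:load}
\sum_K\PP_0(\phi\text{ maps $K$ isomorphically onto }T)\le q^{|T|}N^{-0.9}.
\end{equation}

\noindent\emph{Step 3: a random map in colour $c$.} Choose the points $\phi(y)$, and give every free variable the value of the anchor at its position. By (T3) and Lemma~\ref{lem:surplus}(c), all variables of position $0$ which meet a given edge, or which meet the edges at a given free variable, take their values from a single point of $W(Q)$. That point completes the anchor to a good box. In particular, every $\phi(e)$ has dense colour $c$.

Split the free variables into $g'$ rounds so that no edge meets two variables of the same round. Round by round, resample each free variable uniformly from the values which keep all the pairs $\phi(e)$ in dense colour $c$. Its current value is one of them. A variable of round $l$ is \emph{safe} if these values make up at least an $\eta_l$ proportion of its domain. The process is driven by one independent seed for each free variable and each terminal. Each value depends on a number of seeds bounded in terms of $g$, and vice versa.

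Given the points $\phi(y)$, the probability that a set of free variables from rounds up to $l$ are all safe and take given values exceeds the uniform probability by a factor of at most $\eta_l^{-1}$ per variable. This has two consequences. First, consider the event that a variable of round $l$ is unsafe although all earlier variables sharing an edge with it are safe. By goodness, it has probability at most $\eta_{l-1}^{-g'}\sqrt{\eta_l}$. These events contribute at most $1/4$ to each sum in Lemma~\ref{lem:LLL}, and if none of them occurs then all variables are safe. Second, take any event about $m$ vertices, intersected with the event that their free variables are safe. Its term in Lemma~\ref{lem:LLL} is at most $C^m$ times its $\PP_0$-probability. We treat all remaining events in this way.

\medskip\noindent\emph{Step 4: avoiding the cover.} We exclude three more kinds of events. Each kind contributes $o(1)$ to each sum in Lemma~\ref{lem:LLL}.

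\emph{Collisions.} These are the events $\phi(x)=\phi(x')$ with $x\neq x'$ and $\chi(x)=\chi(x')$. For every point $\pi$ we have $\sum_{x'}\PP_0(\phi(x')=\pi)=o(1)$. For vertices with only free variables, this holds as $n=o(N^3)$. For $X$ it holds by our assumption on $|X|$, and for terminals by (P4). Every other vertex is distributed as a nearby terminal with some coordinates made uniform, so (P4) applies again. Finally, $x$ is independent of all but $C$ vertices $x'$, and a collision with one of these requires two distinct free variables in the private coordinate to agree.

\emph{Crowding.} A \emph{test} consists of a connected $K$ with $|K|\le3/\eps$ and values for some variables, each of which meets $K$ or belongs to a terminal $y$ with $A_y(K)\ne\emptyset$. There are $N^{O(1)}$ tests. Let $\cA$ be the set of possible isomorphic images of $K$ consistent with the values, and put $\mu=|\cA|q^{|K|}N^{-0.9}$. A set of $j$-pairs is \emph{typical} if, for every test, it contains at most $(1+\mu)\log^2N$ members of $\cA$. We exclude the events that $m=\lceil(1+\mu)\log^{3/2}N\rceil$ pairwise unlinked subgraphs are all mapped isomorphically onto members of $\cA$. By~\eqref{eq:load}, their total contribution is at most $(C\mu)^m/m!\le2^{-m}$ per test. If $\phi$ has no collisions and avoids these events, then $\phi(E(H'))$ is typical.

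\emph{Members of the cover.} For each $J$ we exclude the event that $\phi$ maps $J$ isomorphically onto a typical $T\in\cG_c$ with no $c$-heavy pair. Such a $T$ has $|T|\ge2$. Fix an edge $e$ and $m\ge2$. We bound the total $\PP_0$-probability over all $J\ni e$ with $|J|=m$.

First choose the maximal block $B_1$ of $J$ containing $e$, in $C^{|B_1|}$ ways, with $e$ in its first component $K_1$. Next choose the image of an edge of $K_1$ at the root, and $T$ containing this image. By~\eqref{eq:root} and the definition of heavy pairs, the sum of $q^{|T|}$ over these two choices is at most $N^{\rt(K_1)}$. The map on $K_1$ is now determined up to $C^{|K_1|}$ choices.

For $i\ge2$, the images of $K_1,\dots,K_{i-1}$ define a test for $K_i$, provided that $|K_i|\le3/\eps$. If the known coordinates of a terminal grow from $A$ to $A'$, then by (P3) the new ones have at most
\[
\min\big(N^{\wt(A')-\wt(A)},\,N^{(1-\wt(A))_+}\log^2N\big)\le N^{\min(1,\wt(A'))-\min(1,\wt(A))}\log^2N
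\]
possible values. Hence $|\cA|q^{|K_i|}\le N^{\sigma_i}$. Since $T$ is typical and $|T|\le N^3$, in every case $K_i$ has at most $2N^{c_i}\log^2N$ possible images in $T$. By Claim~\ref{cl:E}(a), the block $B_1$ thus contributes a factor $(C\log^2N)^{|B_1|}N^{-\net(B_1)}$, where the powers of $q$ have been used in the sum over $T$.

For each further block $B$, let its first component $K_1$ be the preimage of the first unused component of $T$, in a fixed order. By~\eqref{eq:root}, there are $C^{|B|}N^{\rt(K_1)-1}$ choices for $B$ and the map on $K_1$. We treat its other components as before, so $B$ contributes a factor $(C\log^2N)^{|B|}N^{-1-\net(B)}$. If $|B_1|=1$, then there is a further block. By Claim~\ref{cl:net}, the total is at most $(C\log^2N\cdot N^{-\eps})^m$. Its sum over $m\geq2$ is $o(1)$, even with the extra factor $C^m$.

By Lemma~\ref{lem:LLL}, some outcome avoids all these events. The set $\phi(E(H'))$ has dense colour $c$, so it lies in the container and has no $c$-heavy pair. It is typical, so it contains no member of $\cG_c$. It represents a copy of $H'$, and by (P1) the vertices $u_x$ extend this copy to a low copy of $H$ using edges of $E_c$. Hence it is an edge of $\cH_c$, which is the desired contradiction.
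\end{proof}

\subsection{Finding the pins}

Proposition~\ref{prop:embed} says that no core can be given enough pins. We use this to select vertices of level $j$ which are useless as pins for all cores at once.

\begin{lemma}\label{lem:select}
Take a $j$-record from Lemma~\ref{lem:record} and at most $R$ cores for it. There is a selection $\lambda_j$ with the following property. For each of the cores $Q$, with colour $c$, lowest level $i_1$ and pattern $I^*$, there are $A_Q\subseteq W(Q)$ and $A'_Q\subseteq\Pi$ with
\[
|W(Q)\setminus A_Q|=o(N^3)\qquad\text{and}\qquad|\Pi\setminus A_Q'|\le4R\theta N^3,
\]
such that the void of colour $c$ and pattern $I^*$ between $\{i_1\}\times A_Q$ and $\{j\}\times A'_Q$ is sparse.
\end{lemma}
\begin{proof}
Let the cores be $Q_1,\dots,Q_m$, where we may assume $m\geq1$. For each $Q_i$ take a pinning with as many pins as possible, and let $B_i$ be given by Lemma~\ref{lem:plant} for its leftover. By Proposition~\ref{prop:embed}, both marginals of a uniform pair $(h_i,v_i)\in B_i$ have atoms at most $\beta=N^{3\kappa_j/2-3}$. Form a Markov chain
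\[
u,\ h_1,\ v_1,\ h_2,\ v_2,\ \dots,\ h_m,\ v_m,\ \pi
\]
as follows. Each $(h_i,v_i)$ is uniform in $B_i$, and $\pi$ is uniform in $\Pi$. The vertex $u$ is $(h_1,b)$, with $b\in[\Delta_j^2]$ uniform and independent. The pairs $(v_i,h_{i+1})$ and $(v_m,\pi)$ are coupled by Lemma~\ref{lem:couple} applied to $\Lambda_j$. With probability $1-o(1)$ the points $h_1$ and $\pi$ are $j$-close, so that $(\pi,u)$ is a node. Let $\mu$ be the law of $(\pi,u)$.

Fix $Q=Q_i$. A \emph{neighbour} of a node $z=(\pi,u)$ of level $j$ is a point $\pi'\in W(Q)$ such that $z$ and $(\pi',\lambda_{i_1}(\pi'))$ lie in a chosen clique of pattern $I^*$ and the edge $u\lambda_{i_1}(\pi')$ has colour $c$. Greedily choose a maximal set $\cU_Q$ of nodes $z$, each with a set $N_z$ of $D$ neighbours, subject to
\begin{equation}\label{eq:cap}
\sum_{z:\,\pi'\in N_z}\mu(z)\le\frac{D\log^{1/4}N}{N^3}\qquad\text{for all }\pi'.
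\end{equation}
Let $A_Q$ be the set of $\pi'\in W(Q)$ for which the sum is at most half of this bound. Then $|W(Q)\setminus A_Q|=o(N^3)$. As $\mu(z)\le N^{-3}$, every node outside $\cU_Q$ has fewer than $D$ neighbours in $A_Q$.

We claim that $\mu(\cU_Q)\le3\theta$. Suppose not. For each first coordinate $h$ of $B_i$, sample $u_h$ from the law of $u$ given $h_i=h$. For each second coordinate $v$, sample $\pi_v$ from the law of $\pi$ given $v_i=v$. Make all these choices independently. By the Markov property, $(\pi_v,u_h)$ has law $\mu$ when $(h,v)$ is uniform in $B_i$. Let $B'$ consist of the pairs for which $(\pi_v,u_h)\in\cU_Q$ and $u_h$ differs from all other $u_{h'}$ and from the vertices of the old pins. The atoms of $u$ are at most $\beta/\Delta_j^2$, so the last requirement fails for an expected $o(1)$ proportion of the pairs. Hence $|B'|\ge\theta|B_i|$ with probability at least $\theta$.

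For each $\pi'$, the number of $(h,v)\in B_i$ with $\pi'\in N_{(\pi_v,u_h)}$ splits into $C$ sums of independent indicators. By~\eqref{eq:cap} and Chernoff's inequality, with probability $1-o(1)$ it is at most $C|B_i|D\log^{1/4}N/N^3$ for all $\pi'$. Fix an outcome with both properties, and enlarge the planting by Lemma~\ref{lem:plant}. Give a new pin labelled $h$ the vertex $u_h$, and give its terminal in a tree labelled $v$ the set $N_{(\pi_v,u_h)}$. Then (P1) and (P2) hold, (P3) follows from (G3), and (P4) holds because there are at least $|B_i|/\ell'$ new pins. This contradicts the choice of the pinning, and proves the claim.

Now sample $\lambda_j(\pi)$ from the law of $u$ given $\pi$, independently for all $\pi$. We expect at most $3R\theta N^3$ of the resulting nodes to lie in some $\cU_Q$. We expect $o(N^3)$ points $\pi$ to receive a vertex $(h,b)$ with $h$ not $j$-close to $\pi$, or a vertex received by another point. Fix an outcome with at most $4R\theta N^3$ exceptions in all. Give each point $\pi$ of the second kind an unused vertex $(\pi,b)$, which exists as at most $\Delta_j$ points are $j$-close to $\pi$. Finally, let $A'_Q$ be the set of $\pi$ with $(\pi,\lambda_j(\pi))\notin\cU_Q$.
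\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Take any selections $\lambda_1$ and $\lambda_2$. For $j=3,\dots,L$ in turn, apply Lemma~\ref{lem:record} to the selections and voids obtained so far. Then take the cores from Lemma~\ref{lem:cores}, and obtain $\lambda_j$ and one new void for each core from Lemma~\ref{lem:select}.

Consider a random \emph{large box}, which has independent uniform values at $M'$ positions in every coordinate. Any $2M+1$ positions in each coordinate, relabelled in order by $[-M,M]$, form a uniformly random box. By~\eqref{eq:const} and a union bound, we can fix a large box with the following properties for all $j$.
\begin{enumerate}[label=(\roman*),nosep]
\item Every selected $j$-clique whose points come from positions which agree on its pattern, and are pairwise distinct in every other coordinate, is fine.
\item Every sub-box which is valid for a frame has its centre in $W(Q)$ for one of our cores $Q$ with this frame.
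\item For each of our cores $Q$, no point of the large box lies in $W(Q)\setminus A_Q$ or in $\Pi\setminus A'_Q$.
\end{enumerate}

Whenever $\sgn(\mathbf p'-\mathbf p)$ is a word, give $(\mathbf p,\mathbf p')$ a \emph{table}. For all $i<i'<j\le L$, it lists the dense colour of the $j$-pair with the pattern of this word between the point of $\mathbf p$ in level $i$ and the point of $\mathbf p'$ in level $i'$. By the product Ramsey theorem~\cite{GRS}, applied once for each word, there is a sub-box $\omega$ in which the table depends only on the word. By~\eqref{eq:scheme}, all words of some scheme have the same table. This table is an $(r+1)$-colouring of the triples in $[L]$. By Ramsey's theorem there are
\[
i_1<\dots<i_{t'}<j<j',\qquad t'=\max(t,r_4),
\]
all of whose triples have the same colour $c$.

The points $\omega(iw^*)$ in the levels $i<j$ form a selected $j$-clique of pattern $I^*$. It is fine by (i), and its pairs between the levels $i_1,\dots,i_{t'}$ have dense colour $c$. So $c\ne0$. Hence $\omega$ is valid, in the $j$-record, for the frame given by the scheme, $c$ and $i_1,\dots,i_t$. By (ii) and (iii), some core $Q$ with this frame has $\omega(\mathbf 0)\in A_Q$ and $\omega(w^*)\in A'_Q$. The $j'$-pair of pattern $I^*$ between $(i_1,\omega(\mathbf 0))$ and $(j,\omega(w^*))$ therefore lies in a void of colour $c$, so $c$ is not available at it. But its dense colour is the colour of the triple $(i_1,j,j')$, which is $c$. This contradiction refutes~\eqref{eq:assume}.
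\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that the largest size-Ramsey number of an $n$-vertex graph of maximum degree three is $O(n^{4/3-\eps})$, while a graph which is universal for this class needs $\Omega(n^{4/3})$ edges. Our $\eps$ comes from several nested Ramsey arguments, and it tends to zero as $r$ grows. We do not know whether one $\eps>0$ works for every number of colours. The main problem, to determine the exponent, remains open. In particular, our result does not decide the conjecture of R\"odl and Szemer\'edi that the exponent exceeds one.

For maximum degree $\Delta$ the universality barrier is at $n^{2-2/\Delta}$, and it is natural to ask whether it can be broken for every $\Delta\geq4$ as well. The chain in Lemma~\ref{lem:select} makes no use of the degree being three. On the other hand, our treatment of small dense subgraphs in Section~\ref{sec:dec} and the construction in Lemma~\ref{lem:layout} are specific to cubic graphs, and would have to be replaced.

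\end{document}
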